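\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{main}{Main Theorem}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\ot{\otimes}
\def\si{\sigma}
\def\ep{\varepsilon}
\def\sk{\mathrm{sk}}
\def\id{\mathrm{id}}
\def\Aut{\operatorname{Aut}}
\def\Inn{\operatorname{Inn}_0}
\def\Ad{\operatorname{Ad}}
\def\ad{\operatorname{ad}}

\begin{document}
\title[]{Isomorphisms between automorphism groups of $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the abstract automorphism group determines a $C^*$-algebra up to
real *-isomorphism, both among the simple algebras and among the separable
algebras without irreducible representations of dimension one or two.
\end{abstract}
\maketitle

\section{Introduction}

The reconstruction problem asks whether a space can be recovered from its group
of symmetries when that group is stripped of its topology. Whittaker \cite{Whi}
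solved it for homeomorphism groups of closed manifolds, Filipkiewicz \cite{Fil}
for diffeomorphism groups, and Rubin \cite{Rub} for many other sufficiently
homogeneous spaces. As the homeomorphisms of a compact Hausdorff space $X$ are
the automorphisms of $C(X)$, the noncommutative form of the problem is the
following. If two $C^*$-algebras have isomorphic automorphism groups, are the
algebras isomorphic? An algebra and its complex conjugate have the same group,
so one has to allow \emph{real *-isomorphisms}, that is, isometric real-linear
bijections which preserve products and adjoints.

The closest result known to us is the recent theorem of Aiello \cite{Aie} that
the automorphism group of the Cuntz algebra $\mathcal O_n$ determines $n$. In
that case the inner automorphisms form the unique minimal normal subgroup. This
connects the question with the work on unitary groups of Dye \cite{Dye} for
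factors, and of Al-Rawashdeh, Booth and Giordano \cite{ABG}, Chand and Robert
\cite{CR}, and Fogang Takoutsing and Robert \cite{FR} for various classes of
unital $C^*$-algebras. In general, however, the automorphism group does not tell
which of its elements come from the algebra. For instance, the algebra of
compact operators on a Hilbert space $H$ has the same automorphism group as
$B(H)$.

Here we solve the problem for all simple $C^*$-algebras, and for all separable
ones under a necessary restriction on representations of dimension one and two.
A related result is Moln\'ar's description \cite{Mol} of the surjections of
$B(H)$ and $C(X)$ which preserve the spectrum of products. He assumes neither
linearity nor continuity, and obtains both by multiplying an unknown element by
rank-one operators or peaking functions and reading off the spectrum. We use
analogous test elements. A group isomorphism is not known in advance to
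preserve spectra, but one piece of spectral information leaves a mark in the
group. Namely, an automorphism having the eigenvalue $-1$ with a noncentral
eigenvector conjugates some element of order greater than two to its inverse.
The tests show how long a product of conjugates of a given automorphism has to
be for this to happen. From that length we recover the norm, and then the
linear structure. The outcome is the following.

\begin{main}
Let $A$ and $B$ be $C^*$-algebras, with or without unit, which satisfy one of
the following conditions:
\begin{itemize}
\item[(a)] both are simple;
\item[(b)] both are separable and have no irreducible representation of
dimension one or two;
\item[(c)] both are separable and prime and have no one-dimensional
representation.
\end{itemize}
If $\Theta:\Aut(A)\to\Aut(B)$ is any group isomorphism, then there is a real
*-isomorphism $\Phi:A\to B$ such that
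\[
\Theta(\alpha)=\Phi\alpha\Phi^{-1}\qquad(\alpha\in\Aut(A)).
\]
In the cases {\rm (a)} and {\rm (c)} the map $\Phi$ is linear or
conjugate-linear.
\end{main}

This is deduced from Theorems~\ref{T:ideal} and~\ref{T:sep} below, which also
apply to many subgroups of $\Aut(A)$. Examples show that none of the three
assumptions in (b) can be omitted. We also prove that already the first-order
theory of $\Aut(\mathcal O_n)$ determines $n$.

Several ideas are borrowed. Proving continuity by means of products of
conjugates goes back to van der Waerden \cite{vdW}, and was developed for
operator algebras in \cite{DT,CR}. The use of an element which moves a small
support off itself is familiar from transformation groups \cite{BIP}, and our
peaking elements are a form of the excision of pure states \cite{AAP}.
Theorem~\ref{T:rep} is modelled on the theory of Lie isomorphisms of factors
\cite{Mie}. The last step adapts Brown's idea of recognizing a separable algebra
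inside its multiplier algebra \cite{Bro}, using derivations built as in
\cite{AP}.

\section{Results}

We begin with our conventions. Automorphisms and representations are
complex-linear and preserve adjoints, and irreducible representations are
nonzero. Ideals are closed, complex and two-sided unless we say otherwise. The
spectrum is denoted by $\si(.)$. We write $(\ad x)(y)=[x,y]=xy-yx$ and
$(\Ad u)(y)=uyu^*$, and $\xi\ot\eta$ is the operator
$\zeta\mapsto\langle\zeta,\eta\rangle\xi$.

For a $C^*$-algebra $A$, let $\tilde A$ be $A$ if $A$ has a unit and its
unitization otherwise. Automorphisms and irreducible representations are
extended to $\tilde A$ without change of notation. Let $A_\sk$ be the set of
skew-adjoint elements of $A$, let $U_0(A)\subset\tilde A$ be the group generated
by the $e^a$ $(a\in A_\sk)$, and put $\Inn(A)=\{\Ad u:u\in U_0(A)\}$. A subgroup
of $\Aut(A)$ is called \emph{ample} if it contains $\Inn(A)$. The
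\emph{commutator ideal} of $A$ is the intersection of the kernels of its
one-dimensional representations. If $A$ has no nonzero commutative ideal, then
its irreducible representations of dimension at least two separate its points.

We use the following classical facts. For the first two see \cite{Ped}.
\begin{itemize}
\item[(F1)] (Kadison, Kaplansky) Let $\rho_1,\dots,\rho_n$ be inequivalent
irreducible representations of $A$, and let $V_k$ be a unitary on a finite
dimensional subspace $E_k$ of the space of $\rho_k$. Then there is $v\in U_0(A)$
with $\rho_k(v)|_{E_k}=V_k$ for all $k$. If $\rho$ is irreducible on $K$, then
$\rho(U_0(A))$ is strongly dense in the unitary group of $K$, and the image of
the unit ball of $A$ is strongly dense in that of $B(K)$.
\item[(F2)] (Kadison, Sakai) A derivation $\delta$ of $A$ is bounded and leaves
every ideal invariant. If $\rho$ is irreducible on $K$, then
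$\rho(\delta(a))=[T,\rho(a)]$ $(a\in A)$ for some $T\in B(K)$, which can be taken
skew-adjoint if $\delta$ is a *-derivation.
\item[(F3)] (Wintner, Wielandt) A commutator of bounded operators which is a
scalar is zero.
\item[(F4)] (Herstein \cite{Her}) Let $S$ be a complex *-subalgebra of $A$ with
$[S,A]\subset S$. Then $S$ contains the algebraic ideal generated by $[S,S]$. If
$S$ is commutative, then it is central.
\end{itemize}
To see (F4), use $[x,y]a=[x,ya]-y[x,a]$ and $a'z=[a',z]+za'$. If $S$ is
commutative and $x\in S$ is skew-adjoint, then $e^{tx}ae^{-tx}=a+t[x,a]$ is
bounded in $t\in\R$, so $[x,a]=0$.

An element $\gamma$ of a group $G$ is called \emph{reversing} if
$\gamma\beta\gamma^{-1}=\beta^{-1}\neq\beta$ for some $\beta\in G$. For
$\alpha\in G$, let $N_G(\alpha)$ be the least $n$ such that some product of $n$
conjugates of $\alpha^{\pm1}$ is reversing, and let $N_G(\alpha)=\infty$ if there
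is no such $n$. Our first result says that this number measures the distance of
an automorphism from the identity.

\begin{theorem}\label{T:norm}
Let $A$ be a $C^*$-algebra without nonzero commutative ideals, let $G$ be an
ample subgroup of $\Aut(A)$, and let $\id\neq\alpha\in G$. Then $\alpha$ does not
centralize $\Inn(A)$, and
\[
\tfrac12\le N_G(\alpha)\,\|\alpha-\id\|\le 42 .
\]
\end{theorem}

\begin{proof}
We start with the lower bound. Suppose that $\gamma\beta\gamma^{-1}=\beta^{-1}$
and $r=2\|\gamma-\id\|<1$. For every $j$ we have
\[
\|\beta^{2j}-\id\|=\|\beta^j-\gamma\beta^j\gamma^{-1}\|\le r .
\]
So the means $S_n=\frac1n\sum_{j=0}^{n-1}\beta^{2j}$ are invertible with
$\|S_n^{-1}\|\le(1-r)^{-1}$. Since $\|(\beta^2-\id)S_n\|\le 2/n$, we get
$\beta^2=\id$. Thus a reversing element is at distance at least $1/2$ from
$\id$, while a product of $n$ conjugates of $\alpha^{\pm1}$ is at distance at
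most $n\|\alpha-\id\|$ from it.

Next we test $\alpha$ against a rank-one operator. Let $m$ be the least positive
integer with $\pi/m<\|\alpha-\id\|$. Choose an irreducible representation $\rho$
on a space $K$ with $\dim K\ge2$ and $\|\rho\alpha-\rho\|>\pi/m$. We claim that
for some $v\in U_0(A)$ the operator $\rho(\alpha(v)v^*)$ has a two-dimensional
invariant subspace $E$ on which its eigenvalues are $e^{\pm i\pi/(2m)}$.

If $\rho\alpha$ and $\rho$ are inequivalent, then by (F1) we can prescribe
$\rho(\alpha(v))$ and $\rho(v)$ independently on any two-dimensional $E$, and the
claim follows. Otherwise $\rho\alpha=(\Ad U)\rho$ with a unitary $U$. Let $d$ be
the diameter of $\si(U)$ and put $\theta=\pi/(4m)$. From
$\|\rho\alpha-\rho\|\le2d$ we get $d/2>\theta>\sin\theta$. The numerical range of
$U$ is convex, and its closure contains a point of modulus $1$ and a point of
modulus $\sqrt{1-d^2/4}<\cos\theta$. Hence
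$|\langle U\zeta,\zeta\rangle|=\cos\theta$ for some unit vector $\zeta$. Let
$V=1-2\zeta\ot\zeta$ and let $E$ be the span of $\zeta$ and $U\zeta$. On $E$, the
product $(UVU^*)V^*$ of two reflections has determinant $1$ and trace
$4\cos^2\theta-2=2\cos2\theta$. By (F1) there is $v\in U_0(A)$ with $\rho(v)=V$
on the $V$-invariant space $E+U^*E$. Then $\rho(\alpha(v)v^*)=UVU^*V^*$ on $E$,
which proves the claim.

In particular, $\alpha(v)v^*$ is not central, so $\alpha$ does not commute with
$\Ad v$. Put $y=(\alpha(v)v^*)^m\in U_0(A)$. There is an orthonormal basis
$\xi,\eta$ of $E$ with $\rho(y)\xi=i\xi$ and $\rho(y)\eta=-i\eta$. The unitary
$\xi\mapsto\eta$, $\eta\mapsto-\xi$ also has the eigenvalues $\pm i$. So by (F1)
some conjugate $z$ of $y$ in $U_0(A)$ satisfies $\rho(z)\xi=\eta$. Since
\[
\Ad(\alpha(v)v^*)=\alpha\cdot(\Ad v)\alpha^{-1}(\Ad v)^{-1},
\]
each of $\Ad y$ and $\Ad z$ is a product of $2m$ conjugates of $\alpha^{\pm1}$.

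We now use peaking functions to pass from the vector $\xi$ to the algebra. The
positive element
\[
b=(y-i)^*(y-i)+z^*(y+i)^*(y+i)z\in\tilde A
\]
satisfies $\rho(b)\xi=0$, so $0\in\si(b)$. Let $\ep=1/100$. Choose continuous
functions $f_0,f_1,\dots,f,g:[0,\infty)\to[0,1]$ which vanish on
$[\ep^2,\infty)$, equal $1$ at $0$, and satisfy
\[
f_nf_{n+1}=f_{n+1},\qquad f_nf=f,\qquad fg=g .
\]
Put $h_n=f_n(b)$, $h=f(b)$ and $k=g(b)\ne0$. These elements belong to $A$,
because $b-4\in A$. We shall find $x\in A_\sk$ such that
\begin{equation}\label{E:move}
h\,e^xye^{-x}z\,h=0 .
\end{equation}

Represent $\tilde A$ faithfully, and let $p$ be the spectral projection of $b$
for $[0,\ep^2]$. Then $\|(y+i)zp\|\le\ep$ and, as $y$ is normal,
$\|p(y-i)\|=\|(y-i)p\|\le\ep$. From $2i\,pzp=p(y+i)zp-p(y-i)zp$ we obtain
$\|pzp\|\le\ep$, and hence $\|pyzp\|\le2\ep$. For $c\in A$ with $c=pcp$ define
\[
x(c)=cz^*-zc^*\in A_\sk,\qquad w(c)=e^{x(c)}ye^{-x(c)}z .
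\]
We compute
\[
p[x(c),y]zp+2ic=cz^*(y+i)zp-p(y-i)c-(pzp)c^*yzp+pyzc^*(pzp),
\]
and the right-hand side has norm at most $4\ep\|c\|$. If
$\|x\|,\|x'\|\le4\ep$, then the exponential series gives
\[
\|e^{\ad x}y-e^{\ad x'}y-[x-x',y]\|\le2(e^{8\ep}-1)\|x-x'\| .
\]
The map $c\mapsto x(c)$ is real-linear of norm at most $2$, and
$4\ep+4(e^{8\ep}-1)<1$. Therefore
\begin{equation}\label{E:contr}
\|p(w(c')-w(c))p+2i(c'-c)\|\le\|c'-c\|\qquad(\|c\|,\|c'\|\le2\ep).
\end{equation}
Define recursively
\[
c_0=0,\qquad r_n=h_nw(c_n)h_n,\qquad c_{n+1}=c_n+r_n/(2i).
\]
These are elements of $A$ supported by $p$. We assert that
$\|r_n\|\le2^{1-n}\ep$. For $n=0$ this follows from $\|pyzp\|\le2\ep$. If it
holds up to $n$, then $\|c_n\|,\|c_{n+1}\|\le2\ep$. Moreover,
$h_{n+1}r_nh_{n+1}=h_{n+1}w(c_n)h_{n+1}$, so
\[
r_{n+1}=h_{n+1}\bigl(p(w(c_{n+1})-w(c_n))p+r_n\bigr)h_{n+1},
\]
and \eqref{E:contr} gives $\|r_{n+1}\|\le\|r_n\|/2$. Consequently $c_n$ converges
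to some $c$, and $hw(c)h=\lim hr_nh=0$. This is \eqref{E:move} with $x=x(c)$.

It remains to produce the eigenvalue $-1$. Write $w=w(c)$ and $h'=whw^*$. By
\eqref{E:move} we have $hh'=h'h=0$, $(h'-h)k=-k$ and $(h'-h)wk=wk$. So the
unitary
\[
s=we^{i\pi h/2}w^*e^{-i\pi h/2}=e^{i\pi(h'-h)/2}
\]
satisfies $sk=-ik$ and $swk=iwk$, whence $s(wk)s^*=-wk$. The element
$a=wk-kw^*\in A_\sk$ is nonzero because $ak=wk^2$, and $sas^*=-a$. In particular
$a$ is not central. For small $t>0$ the automorphism $\beta=\Ad e^{ta}\in G$ has
$\beta^2\ne\id$, and $\Ad s$ conjugates it to its inverse. Thus $\Ad s$ is
reversing. As $\Ad w$ is a product of $4m$ conjugates of $\alpha^{\pm1}$, the
automorphism $\Ad s$ is a product of $8m$ of them. Finally,
$8m\|\alpha-\id\|\le8(\pi+2)<42$.
\end{proof}

We next use this estimate to differentiate an abstract isomorphism. \emph{In
Theorems~\ref{T:rep}, \ref{T:ideal} and~\ref{T:sep}, $A$ and $B$ are
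$C^*$-algebras without nonzero commutative ideals, $G\subset\Aut(A)$ and
$G'\subset\Aut(B)$ are ample, and $\Theta:G\to G'$ is a group isomorphism.}

Since $N_{G'}(\Theta(\alpha))=N_G(\alpha)$ and
$\|\alpha-\beta\|=\|\alpha\beta^{-1}-\id\|$, Theorem~\ref{T:norm} shows that
$\Theta$ and $\Theta^{-1}$ are Lipschitz with constant $84$. A norm continuous
one-parameter group of automorphisms is generated by a bounded *-derivation. So
there are *-derivations $\delta_a$ of $B$ and $\delta'_b$ of $A$ such that
\[
\Theta(\Ad e^{ta})=e^{t\delta_a},\qquad \Theta^{-1}(\Ad e^{tb})=e^{t\delta'_b}
\qquad(a\in A_\sk,\ b\in B_\sk,\ t\in\R).
\]
We have $\|\delta_a\|\le168\|a\|$. The relation
$\|\Ad e^{t(a+a')}-\Ad e^{ta}\Ad e^{ta'}\|=O(t^2)$ is preserved by $\Theta$, so
$a\mapsto\delta_a$ is real-linear. It is also clear that
\begin{equation}\label{E:equi}
\delta_{\alpha(a)}=\Theta(\alpha)\delta_a\Theta(\alpha)^{-1},\qquad
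\delta'_{\Theta(\alpha)(b)}=\alpha\delta'_b\alpha^{-1}\qquad(\alpha\in G).
\end{equation}
Taking $\alpha=\Ad e^{ta'}$ and $\alpha=e^{t\delta'_b}$ in the first equality and
differentiating at $t=0$, we obtain
\begin{equation}\label{E:lie}
\delta_{[a',a]}=[\delta_{a'},\delta_a],\qquad
\delta_{\delta'_b(a)}=-\ad\delta_a(b).
\end{equation}

\begin{theorem}\label{T:rep}
Let $\rho$ be an irreducible representation of $B$ on $K$ such that
$\rho\delta_a\ne0$ for some $a\in A_\sk$. Then there is a linear or
conjugate-linear *-homomorphism $\psi:A\to B(K)$ such that
\begin{equation}\label{E:rep}
\rho(\delta_a(b))=[\psi(a),\rho(b)]=-\psi(\delta'_b(a))
\qquad(a\in A_\sk,\ b\in B_\sk).
\end{equation}
\end{theorem}

\begin{proof}
Let $Q=B(K)/\C1$ and write $\dot X$ for the class of $X$. This is a dual Banach
space with a weak* continuous involution and a separately weak* continuous Lie
bracket. For $a\in A_\sk$ put $L(a)=\dot T$, where $T$ implements $\delta_a$ as
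in (F2). For any $T\in B(K)$ and any unit vector $\eta$ we have
$[T,\xi\ot\eta]\eta=T\xi-\langle T\eta,\eta\rangle\xi$. Hence, by (F1),
\begin{equation}\label{E:dist}
\|T-\langle T\eta,\eta\rangle1\|\le\sup\{\|[T,\rho(b)]\|:b\in B,\ \|b\|\le1\}.
\end{equation}
So $L$ is bounded. Extend it complex-linearly to $A$, and then to a weak*
continuous map of the von Neumann algebra $M=A^{**}$ into $Q$. This map is
nonzero and preserves adjoints. By \eqref{E:lie} and separate continuity it also
preserves brackets. Let $\mathcal F$ be the space of finite rank operators on
$K$ with trace zero.

We first show that $L(eM)\supset\dot{\mathcal F}$ whenever $e\in M$ is a central
projection with $L(eM)\ne0$. Let $b\in B_\sk$. The normal extension $\alpha_t$ of
$e^{t\delta'_b}$ fixes $e$, since $t\mapsto\alpha_t(e)$ is a norm continuous
path of central projections. By \eqref{E:equi},
\[
L(\alpha_1(x))=\rho(e^b)L(x)\rho(e^b)^*\qquad(x\in M).
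\]
So the image of the unit ball of $eM$ is invariant under conjugation by
$\rho(U_0(B))$. Being weak* compact, it is invariant under all unitary
conjugations, by (F1). Take a nonscalar $X$ with $\dot X\in L(eM)$ and a rank-one
projection $P$ with $(1-P)XP\ne0$. This rank-one nilpotent is a linear
combination of the conjugates of $X$ by the unitaries $\lambda P+1-P$ with
$\lambda^3=1$. Its unitary conjugates span $\mathcal F$, which gives the
assertion.

Now consider $S=\ker L$. Clearly $[S,M]\subset S$. Conversely, suppose that
$[x,M]\subset S$ and $L(x)=\dot X$. By (F3), $X$ commutes with $\mathcal F$, so
it is a scalar. Thus
\[
S=\{x\in M:[x,M]\subset S\}.
\]
The identity $[xy,a]=[x,ya]+[y,ax]$ shows that $S$ is a weak* closed
*-subalgebra containing the centre. Let $(1-e)M$ be the largest weak* closed
ideal contained in $S$, and put $N=eM$. By (F4), $S\cap N=eS$ is commutative, and
hence equal to the centre of $N$. If $e$ were the sum of two nonzero central
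projections $e_1,e_2$, then $L(e_1M)$ and $L(e_2M)$ would be nonzero. They would
commute with each other and both contain $\dot{\mathcal F}$, which is
impossible. So $N$ is a factor, the kernel of $L|_N$ is $\C e$, and
$L(N)\supset\dot{\mathcal F}$. In particular $N\ne\C e$.

Our next step is to identify the rank-one elements. Let $p\in N$ be a projection
different from $0$ and $e$, and write $L(p)=\dot X$ with $X$ self-adjoint and
nonscalar. From $(\ad p)^3=\ad p$ and (F3) we get $(\ad X)^3=\ad X$ on
$\mathcal F+\C1$, hence on $B(K)$ by weak* density. The differences of points of
$\si(X)$ are approximate eigenvalues of $\ad X$, so they belong to
$\{0,1,-1\}$. Therefore $L(p)=\dot q$ for a projection $q\ne0,1$. Put
$p^\perp=e-p$ and $q^\perp=1-q$. Since
\[
p^\perp xp=\tfrac12\bigl((\ad p)^2-\ad p\bigr)(x)\qquad(x\in N),
\]
$L$ induces an injective linear map $\Lambda:p^\perp Np\to q^\perp B(K)q$ whose
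range contains all finite rank operators in $q^\perp B(K)q$. In both corners we
have $[[x,y^*],x]=2xy^*x$. Hence
\begin{equation}\label{E:triple}
\Lambda(xy^*x)=\Lambda(x)\Lambda(y)^*\Lambda(x)\qquad(x,y\in p^\perp Np).
\end{equation}
Choose $x$ so that $\Lambda(x)$ is a partial isometry of rank one. By
\eqref{E:triple}, $x$ is a partial isometry and $xNx=\C x$. So $xx^*$ is a
minimal projection, and we may write $N=B(K_0)$.

Now take $p=\xi_0\ot\xi_0$ of rank one. Then $xx^*x=\|x\|^2x$ for all
$x\in p^\perp Np$. By \eqref{E:triple}, $q^\perp B(K)q$ contains no operator of
rank two with singular values $1$ and $2$. So $q$ or $q^\perp$ has rank one.

Suppose that $q=\eta_0\ot\eta_0$. Then $\Lambda(\xi\ot\xi_0)=V\xi\ot\eta_0$ for a
linear bijection $V:\xi_0^\perp\to\eta_0^\perp$, which is isometric by
\eqref{E:triple}. Extend $V$ to a unitary by $V\xi_0=\eta_0$. The class of
$VxV^*$ equals $L(x)$ if $x$ belongs to $p^\perp Np$ or $pNp^\perp$, if $x$ is a
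commutator of such elements, and if $x=e$. These elements span a weak* dense
subspace of $N$. So $L(a)$ is the class of $\psi(a)=V(ea)V^*$ for all $a\in A$,
and $\psi$ is an irreducible representation.

If instead $q^\perp$ has rank one, let $C$ be a conjugation on $K$ and compose
$L$ with the Lie *-automorphism of $Q$ induced by $X\mapsto-CX^*C$. The
composite sends $p$ to the class of $Cq^\perp C$, so by the preceding paragraph it
comes from an irreducible representation $\psi_0$. Put $\psi(a)=C\psi_0(a)C$.
Again $L(a)$ is the class of $\psi(a)$ for $a\in A_\sk$.

In either case we have the first equality in \eqref{E:rep}. By \eqref{E:lie},
the operator $\psi(\delta'_b(a))+\rho(\delta_a(b))$ commutes with $\rho(B)$, so
it is a scalar. By (F2), applied to $\psi$ or $\psi_0$, we have
$\psi(\delta'_b(a))=[T,\psi(a)]$ for some $T\in B(K)$. The scalar is therefore
$[T-\rho(b),\psi(a)]$, and it is zero by (F3).
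\end{proof}

The equality \eqref{E:rep} matches certain elements of $A$ with elements of $B$.
The following result shows that such elements generate ideals.

\begin{theorem}\label{T:gen}
Let $D$ be a $C^*$-algebra and let $\mathcal T\subset D_\sk$ be a set which is
invariant under $\Inn(D)$ and consists of values of derivations of $D$. Then the
closed complex subalgebra generated by $\mathcal T$ is an ideal. If $D$ has no
two-dimensional irreducible representation, then the closed real subalgebra
generated by $\mathcal T$ is the same ideal.
\end{theorem}

\begin{proof}
Let $R$ be the subalgebra in question. It is self-adjoint and invariant under
$\Inn(D)$, so $[D_\sk,R]\subset R$. Hence $S=R\cap iR$ is a $C^*$-subalgebra with
$[S,D]\subset S$. By (F4) it contains the ideal $D_0$ generated by $[S,S]$. It
suffices to prove that $\mathcal T\subset D_0$, for then $R=D_0$.

Assume that there are $t\in\mathcal T$ and an irreducible representation $\rho$
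on $K$ with $\rho(D_0)=0$ and $X=\rho(t)\neq0$. By (F2) and (F3), $X$ is not a
scalar. On the other hand, $\rho(S)$ is commutative, so it consists of scalars by
(F4). In the complex case $t\in S$, and we have a contradiction.

In the real case $\dim K\ge3$. For $u,v\in U_0(D)$ put $x=t-utu^*$ and
$y=vtv^*$. Then $x^2,y\in R$ and $ix^2\in D_\sk$, so $[x^2,y]\in S$. By (F3) we
get $\rho([x^2,y])=0$. By (F1) it follows that
\[
[(X-UXU^*)^2,VXV^*]=0
\]
for all unitaries $U,V$ on $K$. Take $U=1-2P$, where $P$ is a rank-one projection
not commuting with $X$. Then $X-UXU^*$ is skew-adjoint of rank two, and its
range is invariant under every $VXV^*$. So $X$ leaves every two-dimensional
subspace invariant. As $\dim K\ge3$, it is a scalar, again a contradiction.
\end{proof}

We return to $\Theta$. Let $I$ be the ideal of $A$ generated by the elements
$\delta'_b(a)$, and let $J$ be the ideal of $B$ generated by the elements
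$\delta_a(b)$, where $a\in A_\sk$ and $b\in B_\sk$. By \eqref{E:equi}, these
generating sets, and hence the ideals, are invariant under $G$ and $G'$,
respectively.

\begin{theorem}\label{T:ideal}
Suppose that $A$ and $B$ are both primitive, or that neither has a
two-dimensional irreducible representation. Then $I$ and $J$ are essential
ideals, and there is a real *-isomorphism $\Phi:I\to J$ such that
\[
\Theta(\alpha)(\Phi(x))=\Phi(\alpha(x))\qquad(\alpha\in G,\ x\in I).
\]
In the primitive case $\Phi$ is linear or conjugate-linear.
\end{theorem}

\begin{proof}
Let $J'$ be an ideal of $B$ with $J\cap J'=0$, and let $b\in J'_\sk$. Then
$\delta_a(b)\in J\cap J'=0$ for all $a\in A_\sk$, so $\Theta^{-1}(\Ad e^{tb})$
centralizes $\Inn(A)$. By Theorem~\ref{T:norm}, $\Ad e^{tb}=\id$ for all $t$.
Thus $J'$ is commutative, and $J'=0$. So $J$ is essential, and by symmetry so is
$I$.

It follows that $B$ has a separating family of irreducible representations
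$\rho_j$, on spaces $K_j$, none of which vanishes on $J$. In the primitive case
we take a single faithful one. Identify $B$ with its image under
$\bigoplus\rho_j$. Then $J$ acts nondegenerately on $\bigoplus K_j$. Let $\psi_j$
be given by Theorem~\ref{T:rep} and put $\psi=\bigoplus\psi_j$. We have
\begin{equation}\label{E:match}
\delta_a(b)=[\psi(a),b]=-\psi(\delta'_b(a))\qquad(a\in A_\sk,\ b\in B_\sk).
\end{equation}
If $a\in A_\sk$ and $\psi(a)=0$, then $\delta_a=0$, so $a$ is central. Hence
$\ker\psi$ is a commutative ideal, and $\psi$ is injective. Conjugating its
conjugate-linear summands turns $\psi$ into a faithful representation, so $\psi$
is isometric.

By Theorem~\ref{T:gen}, the elements $\delta'_b(a)$ and $\delta_a(b)$ generate
$I$ and $J$ as closed real algebras if there are no two-dimensional irreducible
representations. In the primitive case they generate them as closed complex
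algebras, and $\psi$ is linear or conjugate-linear. In both cases
\eqref{E:match} yields $\psi(I)=J$. Put $\Phi=\psi|_I$. For $\alpha\in G$ and
$\beta=\Theta(\alpha)$, we obtain from \eqref{E:equi} and \eqref{E:match} that
\[
\Phi\alpha(\delta'_b(a))=\Phi(\delta'_{\beta(b)}(\alpha(a)))
=-\delta_{\alpha(a)}(\beta(b))=-\beta(\delta_a(b))=\beta\Phi(\delta'_b(a)).
\]
So $\Phi\alpha$ and $\beta\Phi$ agree on the generators, and hence on $I$.
\end{proof}

It remains to determine the size of $I$ and $J$. If $A$ is the algebra of
compact operators on an infinite dimensional space $H$ and $B=B(H)$, then
$J\ne B$. For separable algebras, we show that a noncommutative quotient $B/J$
would give $A$ more automorphisms than $B$ can accommodate.

\begin{theorem}\label{T:sep}
In the situation of Theorem~\ref{T:ideal}, assume one of the following:
\begin{itemize}
\item[(i)] $A$ and $B$ are separable, and $G$ and $G'$ contain the exponentials
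of all *-derivations of $A$ and $B$, respectively;
\item[(ii)] each $\delta_a$ belongs to $\ad B_\sk$, and each $\delta'_b$ belongs
to $\ad A_\sk$.
\end{itemize}
Then $I$ and $J$ are the commutator ideals of $A$ and $B$.
\end{theorem}

\begin{proof}
By (F2), one-dimensional representations vanish on $I$ and $J$. By symmetry it
is thus enough to show that $B/J$ is commutative. In case (ii), given
$b\in B_\sk$, we have $\delta'_b=\ad a$ for some $a\in A_\sk$. Then
$\delta_a=\ad b$, so $[b,B]\subset J$, as required.

Assume (i), and keep the notation of the previous proof. Suppose that
$c=[b,b']\notin J$ for some $b,b'\in B_\sk$, and let $2r$ be the distance from
$c$ to $J$. The $C^*$-algebra $D$ generated by $\psi(A)$ and $B$ is separable and
contains $J=\psi(I)$ as an ideal. Let $(d_k)$ be dense in $D$. By the existence
of quasicentral approximate units (see \cite[Section 3.12]{Ped}), $J$ has an
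approximate unit $(e_n)$ of positive contractions with
\[
e_{n+1}e_n=e_n,\qquad\|[e_n,d_k]\|\le2^{-n}\quad(k\le n).
\]
We have $\|c(1-e_n)\|\ge2r$, and $e_n\to1$ strongly. After passing to a
subsequence, the positive elements $f_n=e_{n+1}-e_n$ satisfy $\|cf_n\|\ge r$.
Moreover, $f_nf_l=0$ if $|n-l|\ge2$.

For a set $E$ of even positive integers, let $x_E$ be the strong sum
$\sum_{n\in E}f_n$. It is a positive contraction. If $n$ belongs to exactly one
of the sets $E,E'$, then multiplication on the right by the range projection of
$f_n$ shows that
\[
\|cx_E-cx_{E'}\|\ge\|cf_n\|\ge r .
\]
There are uncountably many sets $E$, and $B$ is separable. So we can fix $x=x_E$
with $cx\notin B$. For every $k$ the product $xe_k$ is a finite sum of elements
of $J$, whence $xJ+Jx\subset J$. The series $\sum_{n\in E}[f_n,d_k]$ converges
in norm, whence $[x,D]\subset J$.

Consider the skew-adjoint operator $y=xb+bx$. By \eqref{E:match} and the
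properties of $x$, we have $[y,\psi(a)]\in J=\psi(I)$ for $a\in A_\sk$. Since $y$
leaves each $K_j$ invariant, and each $\psi_j$ is linear or conjugate-linear,
there is a complex-linear *-derivation $\delta$ of $A$ with
\[
\psi(\delta(a))=[y,\psi(a)]\qquad(a\in A).
\]
By assumption $e^{t\delta}\in G$. Put $\beta_t=\Theta(e^{t\delta})\in\Aut(B)$.
Theorem~\ref{T:ideal} shows that $\beta_t=\Ad e^{ty}$ on $J$. For $z\in J$ it
follows that
\[
\beta_t(b')\beta_t(z)=\beta_t(b'z)=e^{ty}b'e^{-ty}\beta_t(z).
\]
As $J$ acts nondegenerately, $e^{ty}b'e^{-ty}=\beta_t(b')\in B$. Differentiating,
we get $[y,b']\in B$. But $[y,b']-2cx\in J$, so $cx\in B$. This contradiction
finishes the proof.
\end{proof}

We can now deduce the Main Theorem. If one of two simple algebras is $\C$, then
the other has no nontrivial automorphism and is $\C$ as well. In all remaining
cases $A$ and $B$ have no one-dimensional representations, and hence no nonzero
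commutative ideals. Simple algebras and separable prime algebras are primitive
(see \cite{Ped}), so Theorem~\ref{T:ideal} applies. We have $I=A$ and $J=B$, by
simplicity in case (a) and by Theorem~\ref{T:sep}(i) in the cases (b) and (c).
This proves the Main Theorem.

If there are no irreducible representations of dimension one or two, then $\Phi$
is unique. Indeed, $\ad\Phi(a)=\delta_a$ determines $\Phi(a)$ modulo the centre
for $a\in A_\sk$. Hence it determines $\Phi$ on the commutators of skew-adjoint
elements, and these generate $A$ as a closed real algebra by
Theorem~\ref{T:gen}. In particular, let $A$ be simple and different from $\C$
and $M_2(\C)$. Then the outer automorphism group of the group $\Aut(A)$ has order
two if $A$ is isomorphic to its conjugate, and is trivial otherwise.

Let us show that the assumptions in (b) are needed. Let $\mathcal K$ be the
algebra of compact operators on a separable infinite dimensional Hilbert space
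$H$. The algebras $\mathcal K$, $B(H)$ and $\mathcal K+\C1$ have the same
automorphism group. So neither separability nor the absence of one-dimensional
representations can be dropped. For dimension two, let
\[
A_n=\{f\in C([0,1],M_2(\C)\ot M_n(\C)):f(0)\in M_2(\C)\ot1\},
\]
and let $A$ consist of the pairs in $A_2\oplus A_3$ which give the same element
of $M_2(\C)$ at $0$. Automorphisms preserve the dimensions of irreducible
representations. So $\Aut(A)$ consists of the pairs
$(\alpha_2,\alpha_3)\in\Aut(A_2)\times\Aut(A_3)$ which induce the same
automorphism of $M_2(\C)$. Let $\kappa$ be the conjugate-linear *-automorphism
\[
\kappa(f)=(w\ot1)\overline f(w\ot1)^*,\qquad
w=\begin{pmatrix}0&-1\\1&0\end{pmatrix},
\]
of $A_3$. On the quotient $M_2(\C)$ it fixes $SU(2)$ pointwise, so it commutes
there with every automorphism. Hence
$(\alpha_2,\alpha_3)\mapsto(\alpha_2,\kappa\alpha_3\kappa^{-1})$ is an
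automorphism of $\Aut(A)$. By the uniqueness argument above, a real
*-automorphism $\Phi$ implementing it would equal $\id\oplus\kappa$ on the pairs
vanishing at $0$. This forces $\Phi(i1)=(i1,-i1)$, which is not in $A$.

We close with an application to first-order logic. \emph{Let $A$ and $B$ be
infinite dimensional simple unital $C^*$-algebras. If the groups $\Aut(A)$ and
$\Aut(B)$ are elementarily equivalent, then for some ultrafilter $\mathcal U$
there is a linear or conjugate-linear *-isomorphism between the norm ultrapowers
$A_{\mathcal U}$ and $B_{\mathcal U}$.}

Indeed, by the Keisler--Shelah theorem \cite{She} the two groups have isomorphic
ultrapowers with respect to some $\mathcal U$. The ultrapower of $\Aut(A)$ acts
on $A_{\mathcal U}$, and $(\alpha_j)$ acts trivially exactly when
$\lim_{\mathcal U}\|\alpha_j-\id\|=0$. By Theorem~\ref{T:norm} and \L o\'s's
theorem, this happens exactly when no finite product of conjugates of
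$(\alpha_j)^{\pm1}$ is reversing. So the isomorphism matches the two kernels and
induces an isomorphism $\Theta$ between ample subgroups of
$\Aut(A_{\mathcal U})$ and $\Aut(B_{\mathcal U})$. These algebras have no finite
dimensional irreducible representations, since they contain $A$ and $B$
unitally.

We check condition (ii) of Theorem~\ref{T:sep}. For small $t>0$, the automorphism
$e^{t\delta_a}$ is represented by automorphisms $\beta_j$ of $B$ with
$\|\beta_j-\id\|\le1/2$, and $t\delta_a$ is represented by the logarithms
$\log\beta_j$. The logarithm of such an automorphism is a *-derivation
\cite{ZM}, and derivations of simple unital $C^*$-algebras are inner \cite{Sak}.
So $\log\beta_j=\ad b_j$ with $b_j\in B_\sk$, and by \eqref{E:dist} the $b_j$ can
be chosen bounded. Thus $\delta_a$ is inner, and the same holds for $\delta'_b$.
Theorems~\ref{T:ideal} and~\ref{T:sep} now give a real *-isomorphism
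$\Phi:A_{\mathcal U}\to B_{\mathcal U}$. By \eqref{E:dist} the centre of
$B_{\mathcal U}$ is $\C1$, so $\Phi(i1)=\pm i1$, as asserted.

For example, let $A=\mathcal O_n$ and $B=\mathcal O_m$, where $2\le n<\infty$ and
$2\le m\le\infty$. Then $B_{\mathcal U}$ contains $n$ isometries whose range
projections add up to $1$. These relations are stable under small perturbations,
so $B$ contains such isometries too. Hence $(n-1)[1]=0$ in $K_0(\mathcal O_m)$,
which means that $m$ is finite and $m-1$ divides $n-1$. By symmetry $m=n$. Thus
the groups $\Aut(\mathcal O_n)$, which were distinguished up to isomorphism in
\cite{Aie}, have pairwise different first-order theories.

\end{document}
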